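\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Th}{Theorem}
\newtheorem{Co}{Corollary}
\newtheorem{Def}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\begin{center}
{\Large\bf Poisson Statistics for the Phase Shifts of\\ Short Range Central Potentials}
\end{center}

\noindent Claude. Autonomous unpublished manuscript

\begin{abstract}
We consider semi-classical scattering by a smooth short range central
potential, for which the scattering relation is completely integrable.
We prove that for almost every such potential, in every dimension $n\geq2$
and at every energy, trapping or not, the phase shifts converge on the scale
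of their mean spacing to a Poisson process as $h\to0$. No values of $h$ are
excluded. This is the scattering form of the Berry--Tabor conjecture for
these potentials. The proof also gives the conjecture in its original form
for the bound states of almost every smooth central potential in the plane,
and for the Laplacian on almost every smooth sphere of revolution.
\end{abstract}

\noindent
{\bf Keywords and phrases:} Short range potentials, scattering matrix,
scattering relation, phase shifts, level spacings, Berry--Tabor conjecture.

\section{Introduction and Statement of Results}

The semi-classical scattering matrix is a quantization of the classical
scattering relation. A central question is how the dynamics of this relation
shows itself in the spectrum of the matrix. The expected answer is that the
eigenvalues repel one another when the relation is chaotic, and behave like
independent random points when it is integrable and typical. We prove the
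second assertion for central potentials.

\subsection{A Survey of Earlier Results}

Fix $\rho>1$, and let $\cV$ be the Fr\'echet space of smooth even functions
$V:\R\to\R$ with
\[
|V^{(k)}(r)|\leq C_k\langle r\rangle^{-\rho-k},\qquad k=0,1,\dots.
\]
For $V\in\cV$ let $P(h)=-\frac12h^2\Delta+V(|\cdot|)$ on $\R^n$, $n\geq2$.
The scattering matrix $S(\lambda,h)$ at energy $\lambda>0$ acts on spherical
harmonics of degree $l$ as multiplication by $e^{2i\delta_l}$. We put
\[
\omega_l=\omega_l(\lambda,h)=\delta_l/\pi\in\T=\R/\Z,\qquad l=0,1,\dots,
\]
and call these numbers the phase shifts. Each $l$ is counted once, which
removes the multiplicity due to the symmetry.

For general short range potentials at non-trapping energies, Robert and
Tamura \cite{RT} expanded the scattering amplitude as a sum over classical
rays. Alexandrova \cite{A} proved, assuming a polynomial resolvent bound,
that away from the diagonal and near non-trapped rays the amplitude is a
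Fourier integral operator associated to the scattering relation. Structure
theorems of this kind determine the macroscopic distribution of the spectrum.
Under dynamical hypotheses the phase shifts of a compactly supported
potential are equidistributed. See Datchev, Gell-Redman, Hassell and
Humphries \cite{DGHH} for central potentials, and Gell-Redman, Hassell and
Zelditch \cite{GHZ} and Ingremeau \cite{I} for general ones.

Equidistribution does not distinguish integrable from chaotic scattering.
The distinction is expected on the scale of the mean spacing. There
Bl\"umel and Smilansky \cite{BS} predicted random matrix statistics in the
chaotic case. In the typical integrable case the conjecture of Berry and
Tabor \cite{BT}, first made for energy levels, predicts a Poisson process,
and in particular exponentially distributed gaps.

The closest earlier result is that of Zelditch and Zworski \cite{ZZ}. They
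obtained the Poisson pair correlation for the phase shifts of almost every
surface in a family of surfaces of revolution with a cylindrical end. For
eigenvalues of flat tori, with or without flux, the pair correlation was
determined by Sarnak \cite{Sa}, by Eskin, Margulis and Mozes \cite{EMM}, and
by Marklof \cite{Mar2}. VanderKam \cite{Va} treated finitely many higher
correlations, their number depending on the dimension. Finitely many
correlations do not determine the distribution of the gaps.

Sinai \cite{Si} and Major \cite{Maj} proved full Poisson limit laws for the
lattice points in a thin strip about a random curve, which is a model for the
Bohr--Sommerfeld levels. Their curves are not twice differentiable, and so do
not come from smooth Hamiltonians; see the survey \cite{Mar1}. To our
knowledge, the exponential law for the gaps has not been proved before for a
smooth potential or a smooth metric.

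\subsection{Statement of Main Theorem}

The words ``almost every'' refer to any probability measure of the following
kind.

\begin{Def}\label{adm}
Let $V_0,W_1,W_2,\dots\in\cV$. The random potential
$V=V_0+\sum_{i\geq1}t_iW_i$ is admissible if
\begin{enumerate}[(i)]
\item the $t_i$ are independent real random variables, each with a density;
\item the series converges in $\cV$ almost surely;
\item the closed linear span of the $W_i$ contains every even function in
$C_c^\infty(\R\setminus\{0\})$.
\end{enumerate}
\end{Def}

The potential does not depend on $h$. The function $V_0$ is arbitrary, and
the perturbation may be as small as we please. For example, one may take
$t_i$ uniform on $[-\epsilon,\epsilon]$ and
$W_i=(i!)^{-2}r^{2i-2}e^{-r^2}$. Then $V-V_0$ is real analytic and rapidly
decreasing.

Since $\omega_l\to0$ as $l\to\infty$, we restrict the classical angular
momentum $hl$ to a compact interval $J\subset[0,\infty)$ of positive length.
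There are then $|J|/h+\cO(1)$ phase shifts. By a \emph{window} we mean a
finite union $B\subset\R$ of bounded intervals. We put
\[
N_h(\theta,B)=\#\{l:\ hl\in J,\ \omega_l(\lambda,h)\in\theta+hB\},
\qquad\theta\in\T.
\]

\medskip\noindent
{\bf Main Theorem.}
{\it Let $V$ be an admissible random potential. Almost surely the following
holds, simultaneously for all dimensions $n\geq2$, energies $\lambda>0$,
intervals $J$, windows $B$, and arcs $\Gamma\subset\T$ of positive length.
With $\mu=|J||B|$,
\[
\lim_{h\to0}\frac{|\{\theta\in\Gamma:\ N_h(\theta,B)=j\}|}{|\Gamma|}
=e^{-\mu}\frac{\mu^j}{j!},\qquad j=0,1,2,\dots.
\]}

Thus, for a fixed typical potential, the rescaled phase shifts seen from a
random point of $\Gamma$ converge in law to the Poisson process of intensity
$|J|$. There is no averaging over the potential, the energy or $h$, and no
passage to a subsequence. We assume neither a non-trapping condition nor a
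resolvent bound. Some potentials must be excluded, as $V=0$ shows. The proof
does not exhibit an explicit potential for which the conclusion holds, and it
says nothing about chaotic scattering.

As in the work of Sinai and Major, we use factorial moments restricted to
well placed tuples of quantum numbers. Three further observations allow us to
treat smooth potentials and all $h$.
\begin{enumerate}
\item The jets of the classical action at different angular momenta vary
independently with $V$.
\item Only tuples containing at most one close pair need to be estimated.
This avoids the large clusters, on which a smooth action has too little
randomness.
\item A macroscopic deviation from the Poisson law forces deviations in many
distant ranges of angular momentum. It therefore has probability smaller than
any given power of $h$.
\end{enumerate}

We write $|\cdot|$ for Lebesgue measure,
$(X)_k=X(X-1)\cdots(X-k+1)$, and
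\[
\cP_j(\mu)=\sum_{i\geq j}e^{-\mu}\frac{\mu^i}{i!}.
\]
Each $\cP_j$ is Lipschitz with constant $1$, and
$\sum_{j\geq1}\cP_j(\mu)=\mu$. The divided difference of $f$ at the nodes
$s_1,\dots,s_k$, which may be repeated, is denoted by $f[s_1,\dots,s_k]$.

Section \ref{sprel} contains the expansion of the phase shifts and two
probabilistic lemmas. The independence of the classical actions is proved in
Section \ref{sgeom}, and the Main Theorem in Section \ref{spf}. In Section
\ref{sapp} we deduce the exponential law for the gaps, and treat bound states
and spheres of revolution. The one-dimensional asymptotics are derived in the
Appendix.

\section{Preliminaries}\label{sprel}

\subsection{Representation of the Scattering Matrix}

Let $\lambda\neq0$, $r=e^x$, and let $Y_l$ be a spherical harmonic of degree
$l$. The function $r^{1-n/2}w(x)Y_l$ is annihilated by $P(h)-\lambda$ on
$\{r>0\}$ if and only if
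\begin{equation}\label{ode}
h^2w''+(g-s^2)w=0,\qquad g(x)=2e^{2x}\bigl(\lambda-V(e^x)\bigr),
\end{equation}
where $s=h\left(l+\frac{n-2}2\right)$. For $\lambda>0$, the solution which is
regular at $r=0$ satisfies
\begin{equation}\label{defphase}
w=cr^{-1/2}\left(\sin\left(\frac{\sqrt{2\lambda}\,r-\pi s/2}{h}
+\frac\pi4+\pi\omega_l\right)+o(1)\right),\qquad r\to\infty.
\end{equation}

We call $(\lambda,s)$ \emph{regular} if $s>0$ and $s^2$ is not a critical
value of $g$. We have $g\to0$ as $x\to-\infty$ and $|g|\to\infty$ as
$x\to\infty$. Hence regularity is an open condition on $(V,\lambda,s)$. For
fixed $V$ and $\lambda$ it holds for almost every $s$, by Sard's theorem.

At a regular pair, the set $\{g>s^2\}$ has finitely many components, which we
call \emph{zones} and number from left to right. The bounded zones are called
\emph{wells}. The action of a well $Z$ is
\[
\cA=\int_Z\sqrt{g-s^2}\,dx.
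\]
If $\lambda>0$, there is also one unbounded zone $(x_0,\infty)$, whose action
is
\[
\cA=\frac{\pi s}2+\lim_{X\to\infty}
\left(\int_{x_0}^X\sqrt{g-s^2}\,dx-\sqrt{2\lambda}\,e^X\right).
\]
The limit exists because $\rho>1$.

\begin{Def}
A branch consists of a compact rectangle $\Lambda\times J_1$ of regular pairs
$(\lambda,s)$, together with the number of one of the zones.
\end{Def}

A branch persists, on a slightly larger rectangle, for all potentials near
$V$. The next lemma is a form of the classical WKB approximation. It is
proved in the Appendix.

\begin{Lem}\label{wkb}
On each branch there is a function
\begin{equation}\label{phi}
\varphi(\lambda,s;h)=\pi^{-1}\cA(\lambda,s)-\kappa h+h^2\cA_2(\lambda,s),
\end{equation}
with $\kappa=\frac12$ for a well and $\kappa=0$ for the unbounded zone, which
has the following properties. The functions $\cA$ and $\cA_2$ are smooth in
$(\lambda,s)$ and in any finite number of linear parameters in $V$, and their
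derivatives are continuous in $V\in\cV$. Moreover, uniformly for
$s=h(l+\frac{n-2}2)\in J_1$:
\begin{enumerate}[(i)]
\item Let $\lambda>0$, let the branch be that of the unbounded zone, and fix
$\epsilon>0$. If the action $\cA_Z$ of every well $Z$ satisfies
$|\cos(\cA_Z/h)|\geq\epsilon$, then
\[
\omega_l=h^{-1}\varphi(\lambda,s;h)+\cO(h^2)\mod1.
\]
\item Let $\Lambda\subset(-\infty,0)$. To each well, and each
$\lambda\in\Lambda$ at which its function $\varphi$ lies in $h\Z$, there
corresponds an eigenvalue $\lambda+\cO(h^3)$ of the radial part of $P(h)$ in
degree $l$. This correspondence is injective.
\end{enumerate}
\end{Lem}

\subsection{Two Preparatory Lemmas}\label{s2l}

Let $T\subset\R^D$ be an open ball, and let $\cJ\subset\R$ be a finite union
of disjoint compact intervals.

\begin{Def}\label{trial}
A trial consists of a number $h\in(0,1]$, real functions
$\phi\in C^\infty(T\times\cJ)$ and $\psi\in C^\infty(T\times[0,1]\times\cJ)$,
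and a set $\Sigma\subset\cJ$ which in each component of $\cJ$ coincides with
a coset of $h\Z$. We associate with it the function
\[
u(t,\theta,s)=h^{-1}\phi(t,s)+\psi(t,\theta,s)\in\T.
\]
A family of trials is $Q$-regular if the following hold, with positive
constants independent of the trial.
\begin{enumerate}
\item[(R1)] Each derivative of $\phi$ is bounded.
\item[(R2)] For all $t\in T$, $s_1,\dots,s_Q\in\cJ$ and $a\in\R^Q$,
\[
\Bigl|\sum_{k=1}^Qa_k\nabla_t\phi(t,\cdot)[s_1,\dots,s_k]\Bigr|\geq c|a|.
\]
\item[(R3)] $|\partial_t^\beta\psi|\leq C_\beta h^{1/2}$ for all $\beta$, and
$|\partial_\theta\psi|\geq ch^{1/2}$.
\end{enumerate}
\end{Def}

\begin{Lem}\label{dens}
Fix a $Q$-regular family and $0\leq\chi\in C_c^\infty(T)$. Let
$s_1,\dots,s_p\in\cJ$ be distinct, $p\leq Q$, and let
$\theta_1,\dots,\theta_p\in[0,1]$. Suppose that
\[
L_i:=h^{-1}\prod_{j\neq i}|s_i-s_j|\geq h^{1/4},\qquad i=1,\dots,p.
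\]
Then, for small $h$, the image of $\chi\,dt$ under
$t\mapsto(u(t,\theta_i,s_i))_{i=1}^p$ has a continuous density $f$ on $\T^p$,
and
\begin{equation}\label{fbound}
f\leq C\prod_{i=1}^p\max(1,L_i^{-1}).
\end{equation}
If $L_i\geq h^{-1/4}$ for all $i$ in some set of indices, then $f$ differs by
$\cO(h^\infty)$ from its average over the corresponding variables. The
estimates are uniform in the trial and in the $s_i$ and $\theta_i$.
\end{Lem}

\begin{proof}
Let $m\in\Z^p\setminus\{0\}$. Newton's interpolation formula gives, for every
function $F$,
\begin{equation}\label{newton}
\sum_im_iF(s_i)=\sum_{k=1}^pa_kF[s_1,\dots,s_k],\qquad
a_k=\sum_im_i\prod_{j<k}(s_i-s_j).
\end{equation}
Apply this to $F(s)=\prod_{j\neq i}(s-s_j)$, whose divided differences are
bounded. We obtain
\begin{equation}\label{alower}
h^{-1}|a|\geq c\max_i|m_i|L_i\geq c'h^{1/4}|m|.
\end{equation}
By \eqref{newton}, (R1) and (R2), the function
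$|a|^{-1}\sum_im_i\phi(t,s_i)$ has bounded derivatives in $t$, and its
gradient is bounded below. By (R3) and \eqref{alower}, all the
$t$-derivatives of $h|a|^{-1}\sum_im_i\psi(t,\theta_i,s_i)$ are
$\cO(h^{1/4})$. Integration by parts, with large parameter $h^{-1}|a|$, now
gives
\[
\Bigl|\int\chi(t)\,e^{-2\pi i\sum_jm_ju(t,\theta_j,s_j)}dt\Bigr|
\leq C_M\prod_{i=1}^p(1+|m_i|L_i)^{-M}
\]
for every $M$. These integrals are the Fourier coefficients of the image
measure. Summing over all $m$ gives \eqref{fbound}. If $L_i\geq h^{-1/4}$,
the sum over the $m$ with $m_i\neq0$ is $\cO(h^\infty)$, which gives the last
assertion.
\end{proof}

\begin{Lem}\label{poisson}
\begin{enumerate}[(i)]
\item For $\mu\geq0$ and $\epsilon>0$ there are $K\in\mathbb N$ and
$\epsilon'>0$ with the following property. If $X$ is a random non-negative
integer and $|\mathbb E(X)_k-\mu^k|\leq\epsilon'$ for $1\leq k\leq K$, then
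$\mathbb P(X\geq j)\geq\cP_j(\mu)-\epsilon$ for all $j$.
\item Let $a_j(h),b_j\geq0$. If $\liminf_{h\to0}a_j(h)\geq b_j$ for all
$j\geq1$, and $\limsup_{h\to0}\sum_ja_j(h)\leq\sum_jb_j<\infty$, then
$a_j(h)\to b_j$ for all $j\geq1$.
\end{enumerate}
\end{Lem}

\begin{proof}
If (i) failed, there would be a sequence of counterexamples whose $k$-th
factorial moments tend to $\mu^k$ for every $k$. By the method of moments it
would converge to the Poisson law in distribution, and hence in total
variation. This is a contradiction. For (ii), apply Fatou's lemma to the sum
with the $j$-th term removed.
\end{proof}

\section{Scattering Geometry}\label{sgeom}

A ray with energy $\lambda>0$ and angular momentum $s$, where $(\lambda,s)$
is regular, stays in a plane and is deflected through the angle
\[
\pi-2\int_{x_0}^\infty\frac{s\,dx}{\sqrt{g-s^2}}=2\partial_s\cA(\lambda,s).
\]
The scattering relation is thus an integrable map, generated by the action of
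the unbounded zone. The wells correspond to tori of trapped trajectories. In
this section we show that all these actions vary independently with the
potential.

\begin{Def}
A system is a finite collection of branches on rectangles
$\Lambda\times J_1,\dots,\Lambda\times J_p$ with rational vertices, such that
two branches with the same zone number have disjoint intervals $J_i$.
\end{Def}

We translate the $J_i$ by integers so as to make them disjoint, and call
their union $\cJ$. Different points of $\cJ$ then represent different pairs
$(s,Z)$, and $\cA$ and $\varphi$ are functions on $\Lambda\times\cJ$. We omit
the translations from the notation. There are countably many possible data
for a system, and each of them defines a system for $V$ in an open subset of
$\cV$.

\begin{Lem}\label{indep}
Let the $W_i$ satisfy Definition \ref{adm}(iii), let a system be defined for
$V\in\cV$, and let $Q\in\mathbb N$. Then there are $D\in\mathbb N$ and $c>0$
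such that the action of the potential $V+\sum_{i\leq D}t_iW_i$ satisfies, at
$t=0$,
\begin{equation}\label{rank}
\Bigl|\sum_{k=1}^Qa_k\nabla_t\cA(\lambda,\cdot)[s_1,\dots,s_k]\Bigr|\geq c|a|
\end{equation}
for all $\lambda\in\Lambda$, $s_1,\dots,s_Q\in\cJ$ and $a\in\R^Q$.
\end{Lem}

\begin{proof}
The derivative of the action of a zone $Z$ in the direction $W\in\cV$ is
\begin{equation}\label{variation}
d\cA(W)=-\int e^{2x}W(e^x)\,G_{s,Z}(x)\,dx,\qquad
G_{s,Z}=\mathbf 1_Z\,(g-s^2)^{-1/2}.
\end{equation}
This functional and its derivatives in $s$ are continuous on $\cV$.

Fix $\lambda$ and finitely many distinct pairs $(s_i,Z_i)$. We claim that the
distributions $\partial_s^kG_{s_i,Z_i}$, $k\geq0$, are linearly independent.
Each is smooth away from the endpoints of $Z_i$. Let $x_i$ be the left
endpoint of $Z_i$. It is not an endpoint of $Z_j$ for $j\neq i$. Indeed, this
would force $s_j^2=g(x_i)=s_i^2$, and then $Z_j=Z_i$ because $g'(x_i)>0$.
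Near $x_i$ we may use $y=g-s_i^2$ as a coordinate, and
\[
\partial_s^kG_{s_i,Z_i}=(-2s_i)^k\,\partial_y^k\bigl(y_+^{-1/2}\bigr)
+\sum_{j<k}c_{jk}\,\partial_y^j\bigl(y_+^{-1/2}\bigr).
\]
The distributions $\partial_y^k(y_+^{-1/2})$ are linearly independent modulo
smooth functions, and $s_i\neq0$. The claim follows.

Now fix $s_1,\dots,s_Q\in\cJ$ and $a\neq0$. The functional
$F\mapsto\sum_ka_kF[s_1,\dots,s_k]$ is a non-trivial linear combination of
derivatives of $F$ at the distinct nodes. By the claim and \eqref{variation},
\[
\sum_ka_k\,d\cA(W)[s_1,\dots,s_k]\neq0
\]
for some even $W\in C_c^\infty(\R\setminus\{0\})$. By continuity the same is
true for one of the $W_i$. This condition is open in
$(\lambda,s_1,\dots,s_Q,a)$. Since $\Lambda\times\cJ^Q\times\{|a|=1\}$ is
compact, finitely many $W_i$ suffice, and \eqref{rank} follows.
\end{proof}

\section{Proof of Main Theorem}\label{spf}

We first prove lower bounds for the probability of finding at least $j$
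points in a window. Such bounds allow us to discard any points that we cannot
control. The matching upper bounds will follow from the total number of
points.

Let $\Omega\subset\cJ\times\R$ be a finite union of compact rectangles, with
slices $\Omega_s=\{y:(s,y)\in\Omega\}$. Given a trial, $t$ and $\theta$, we
call $s\in\Sigma$ a \emph{hit} if
\[
u(t,\theta,s)\in h\Omega_s\mod1.
\]
Let $N(t,\theta)$ be the number of hits.

\begin{Prop}\label{abstract}
For every $\Omega$ and $\epsilon>0$ there is $Q$, independent of $D$ and $T$,
with the following property. Consider a $Q$-regular family in which, for each
$h_1>0$, at most $Ch_1^{-12}$ trials have $h\geq h_1$. Then, for almost every
$t\in T$, all but finitely many trials satisfy
\begin{equation}\label{lower}
|\{\theta\in[0,1]:\ N(t,\theta)\geq j\}|\geq\cP_j(|\Omega|)-\epsilon
\qquad\text{for all }j.
\end{equation}
\end{Prop}

\begin{proof}
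Take $K$ and $\epsilon'$ from Lemma \ref{poisson}(i) with $\mu=|\Omega|$, and
set
\[
\eta=\frac1{20K^2},\qquad q=\frac{26}\eta,\qquad Q=2Kq.
\]
Divide $\cJ$ into the \emph{blocks} $\cJ\cap[i\delta,(i+1)\delta)$, $i\in\Z$.
We fix $\delta>0$ so small that, whenever $\cJ'$ is obtained from $\cJ$ by
deleting at most $3Kq$ blocks, the number $\mu'=|\Omega\cap(\cJ'\times\R)|$
satisfies
\begin{equation}\label{muprime}
|\mu'^k-\mu^k|\leq\epsilon'/2,\qquad1\leq k\leq K.
\end{equation}
The constants below may depend on $\delta$, and $h$ is assumed small.

\smallskip\noindent
{\it Step 1: the quantities to be estimated.}
Let $I_s(\theta)$ be the indicator that $s$ is a hit; it also depends on $t$.
Let $p_s=h|\Omega_s|=\cO(h)$ be its mean when $u$ is uniform on $\T$. A tuple
$\mathbf s=(s_1,\dots,s_k)\in\Sigma^k$ is \emph{separated} if
$|s_i-s_j|\geq h^\eta$ for $i\neq j$. We write
$I_{\mathbf s}=\prod_iI_{s_i}$ and $p_{\mathbf s}=\prod_ip_{s_i}$.

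A \emph{box} is a product $b=b_1\times\dots\times b_k$ of blocks, not
necessarily distinct, with $1\leq k\leq K$. For each box define
\begin{align*}
X_b&=\int_0^1\sum_{\mathbf s}\bigl(I_{\mathbf s}(\theta)-p_{\mathbf s}\bigr)
\,d\theta,\\
Y_b&=\int_0^1\sum_{\mathbf s}\ \sum_{\substack{s_0\in\Sigma\\
0<|s_0-s_1|<h^\eta}}I_{s_0}(\theta)I_{\mathbf s}(\theta)\,d\theta,
\end{align*}
where $\mathbf s$ runs over the separated tuples in $b$. Put
$U_b=X_b^2+Y_b\geq0$. Two boxes are \emph{distant} if the indices $i$ of the
blocks of one differ by at least $2$ from those of the other.

We shall show that for pairwise distant boxes $b^1,\dots,b^q$ and
$0\leq\chi\in C_c^\infty(T)$,
\begin{equation}\label{moment}
\int\chi(t)\prod_{\nu=1}^qU_{b^\nu}\,dt\leq Ch^{q\eta}.
\end{equation}

\smallskip\noindent
{\it Step 2: a majorant for $U_b$.}
We bound $U_b$ above by an expression
\[
\widetilde U_b=\int_0^1\!\!\int_0^1\sum F\,d\theta\,d\theta'.
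\]
Each term $F$ will depend on $t$ only through the values of $u$ at finitely
many \emph{distinct} points of $\Sigma$, called its nodes. At each node, $u$
is evaluated at just one of $\theta,\theta'$. The \emph{mean} of $F$ is its
average when these values are replaced by independent uniform variables on
$\T$. The \emph{weight} of a collection of terms is the sum of their means,
integrated in $\theta$ and $\theta'$.

The square $X_b^2$ is the integral of the sum of the products
\begin{equation}\label{pair}
\bigl(I_{\mathbf s}(\theta)-p_{\mathbf s}\bigr)
\bigl(I_{\mathbf s'}(\theta')-p_{\mathbf s'}\bigr).
\end{equation}
If $|s_i-s_j'|\geq h^{1/2}$ for all $i,j$, we keep \eqref{pair} as a term.
Its mean is zero.

There are $\cO(h^{-2k+1/2})$ other pairs $(\mathbf s,\mathbf s')$. For them
we bound \eqref{pair} above by
$I_{\mathbf s}(\theta)I_{\mathbf s'}(\theta')+p_{\mathbf s}p_{\mathbf s'}$.
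The constants $p_{\mathbf s}p_{\mathbf s'}$ have weight $\cO(h^{1/2})$. So do
the products $I_{\mathbf s}(\theta)I_{\mathbf s'}(\theta')$ in which
$\mathbf s$ and $\mathbf s'$ have no common point.

Suppose that $\mathbf s$ and $\mathbf s'$ have exactly $r\geq1$ common
points. If one point is a hit at both $\theta$ and $\theta'$, the two values
of $\psi$ differ by an integer plus $\cO(h)$. By (R3) the integer is zero and
$|\theta-\theta'|\leq Ch^{1/2}$. Hence
\[
I_{\mathbf s}(\theta)I_{\mathbf s'}(\theta')\leq
\mathbf 1_{\{|\theta-\theta'|\leq Ch^{1/2}\}}\,I_{\mathbf s}(\theta)
\prod_{s_j'\notin\mathbf s}I_{s_j'}(\theta'),
\]
and we take the right side as a term. There are $\cO(h^{-2k+r})$ such terms,
each of weight $\cO(h^{2k-r+1/2})$.

The summands of $Y_b$ are kept as they are. Each has mean $\cO(h^{k+1})$.
There are $\cO(h^{-k-1+\eta})$ of them, and only $\cO(h^{-k-1+1/2})$ have two
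nodes at distance less than $h^{1/2}$.

We have obtained $0\leq U_b\leq\widetilde U_b$, with terms of three kinds:
\begin{enumerate}[(a)]
\item terms of mean zero, whose nodes are at mutual distance at least
$h^{1/2}$;
\item non-negative terms of total weight $\cO(h^\eta)$, whose nodes are at
mutual distance at least $h^{1/2}$;
\item non-negative terms of total weight $\cO(h^{1/2})$.
\end{enumerate}
The terms are uniformly bounded, and their number is polynomial in $1/h$.
Each has at most $2K$ nodes, and these form a union of two separated sets.
Consequently \emph{each node has at most one other node at distance less than
$h^\eta/2$}, and that distance is at least $h$.

\smallskip\noindent
{\it Step 3: proof of \eqref{moment}.}
We have $\prod_\nu U_{b^\nu}\leq\prod_\nu\widetilde U_{b^\nu}$. Expand the
right side and fix the $2q$ variables of integration. This leads to the
integrals
\begin{equation}\label{prodF}
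\int\chi(t)\,F_1\cdots F_q\,dt,
\end{equation}
where $F_\nu$ is a term of $\widetilde U_{b^\nu}$. Nodes of different factors
are at distance at least $\delta/2$, and there are at most $Q$ nodes in all.
We apply Lemma \ref{dens} to all of them. By the last observation of Step 2,
\begin{align*}
L_i&\geq ch^{-1/2+2K\eta}\geq h^{-1/4}
&&\text{at the nodes of a factor of kind (a) or (b)},\\
L_i&\geq ch^{2K\eta}\geq h^{1/4}
&&\text{at the nodes of a factor of kind (c)}.
\end{align*}

Suppose that some $F_\nu$ is of kind (a). Up to $\cO(h^\infty)$, the joint
density does not depend on the variables of $F_\nu$. The other factors do not
depend on them either. Since $F_\nu$ has mean zero, \eqref{prodF} is
$\cO(h^\infty)$.

Otherwise all the factors are non-negative. By \eqref{fbound}, the integral
\eqref{prodF} is at most a constant times the product of their means, with an
additional factor $h^{-4K^2\eta}=h^{-1/5}$ for each $F_\nu$ of kind (c).
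Summing and integrating, we bound the left side of \eqref{moment} by
\[
C\bigl(h^\eta+h^{1/2-1/5}\bigr)^q+\cO(h^\infty).
\]
This proves \eqref{moment}.

\smallskip\noindent
{\it Step 4: deleting the bad blocks.}
Call a box \emph{bad} if $U_b\geq h^{\eta/2}$. The number of boxes does not
depend on $h$. By \eqref{moment} and Markov's inequality, the set of $t$ for
which a given trial has $q$ pairwise distant bad boxes has
$\chi\,dt$-measure $\cO(h^{q\eta/2})=\cO(h^{13})$. This is summable over the
trials. We apply the Borel--Cantelli lemma with a sequence of functions
$\chi$ exhausting $T$. For almost every $t$, it shows that all but finitely
many trials have no such collection of boxes.

Fix such a $t$ and such a trial. A maximal collection of pairwise distant bad
boxes has fewer than $q$ members. Delete from $\cJ$ the blocks of these boxes
and their neighbors, and call the rest $\cJ'$. At most $3Kq$ blocks have been
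deleted. By maximality, no box formed from blocks of $\cJ'$ is bad.

Let $N^*(\theta)\leq N(t,\theta)$ be the number of hits in $\cJ'$ which have
no other hit at distance less than $h^\eta$. Let $S_k(\theta)$ be the number
of separated $k$-tuples of hits in $\cJ'$. Every tuple counted by $(N^*)_k$
is counted by $S_k$. In every other tuple counted by $S_k$, one of the $k$
entries has another hit at distance less than $h^\eta$. Hence, for $k\leq K$,
\[
0\leq\int_0^1\bigl(S_k-(N^*)_k\bigr)d\theta\leq k\sum_bY_b=\cO(h^{\eta/2}),
\]
where $b$ runs over the boxes contained in $(\cJ')^k$. On the other hand,
\[
\int_0^1S_k\,d\theta
=\sum_{\substack{\mathbf s\in(\Sigma\cap\cJ')^k\\ \text{separated}}}
p_{\mathbf s}+\sum_bX_b=\mu'^k+\cO(h^{\eta/4}).
\]
By \eqref{muprime}, for small $h$ the first $K$ factorial moments of $N^*$
are within $\epsilon'$ of the numbers $\mu^k$. Lemma \ref{poisson}(i) gives
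\eqref{lower}.
\end{proof}

We now return to potentials. Given a system and a dimension $n$, let
$\Sigma_h\subset\cJ$ consist of the points $h(l+\frac{n-2}2)$ in each $J_i$.
We use two functions $\Phi(\lambda,\alpha,s;h)$, the first for phase shifts
and the second for eigenvalues:
\begin{align}
\Phi&=\varphi(\lambda,s;h)-\alpha,
&&\lambda\in\Lambda,\quad\alpha\in[0,1],\label{typeP}\\
\Phi&=\varphi(\alpha,s;h),
&&\alpha\in\Lambda\subset(-\infty,0).\label{typeE}
\end{align}
In \eqref{typeE} the parameter $\lambda$ is absent. In both cases
$\tau=\partial_\alpha\Phi|_{h=0}$ does not vanish. By a \emph{root} belonging
to $s\in\Sigma_h$ we mean a solution $\alpha$ of $\Phi\in h\Z$. Let
$\mathcal N_h(\alpha,B)$ be the number of $s\in\Sigma_h$ which have a root in
$\alpha+h^2B$.

\begin{Prop}\label{random}
Let $V$ be an admissible random potential. Almost surely the following holds
for every system defined for $V$, every $n$, either choice of $\Phi$, every
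window $B$ and every $\epsilon>0$. For all sufficiently small $h$, and all
$\lambda$, $\alpha_0$ and $j$,
\[
|\{\theta\in[0,1]:\ \mathcal N_h(\alpha_0+h^{3/2}\theta,B)\geq j\}|
\geq\cP_j(\mu)-\epsilon,
\]
where $\mu=|B|\int_{\cJ}|\tau(\lambda,\alpha_0,s)|\,ds$.
\end{Prop}

\begin{proof}
Fix the data of a system, $n$, the choice of $\Phi$, a rational $\epsilon>0$,
and a set $\Omega$ made of rectangles with rational vertices. There are
countably many such choices. Let $Q$ be given by Proposition \ref{abstract}.

For each large integer $i$, consider all parameter values
\[
h\in(2^{-i-1},2^{-i}],\qquad h,\lambda,\alpha_0\in2^{-4i}\Z.
\]
There are $\cO(2^{12i})$ of them. To each we assign $\Sigma=\Sigma_h$ and
\[
\phi=\Phi(\lambda,\alpha_0,s;h),\qquad
\psi=h^{-1}\bigl(\Phi(\lambda,\alpha_0+h^{3/2}\theta,s;h)-\phi\bigr).
\]
The number of hits is determined by $V$, these parameters and $\theta$. Let
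$\mathcal E\subset\cV$ be the Borel set of potentials for which the system is
defined and \eqref{lower} fails for infinitely many of the parameter values.
We claim that $V\notin\mathcal E$ almost surely.

Let $\mathcal U_D\subset\cV$ be the open set on which the system is defined
and \eqref{rank} holds for $W_1,\dots,W_D$ and some $c>0$. By Lemma
\ref{indep}, the sets $\mathcal U_D$ cover $\mathcal E$. Fix $D$ and all the
coefficients $t_{D+1},t_{D+2},\dots$. The set of $t\in\R^D$ for which
$V\in\mathcal U_D$ is open. It is a countable union of balls $T$ whose
closures it contains. On each such ball the functions $\phi,\psi$ with $h$
small form a $Q$-regular family of trials. Indeed, (R1) and (R3) follow from
Lemma \ref{wkb} and $\tau\neq0$, and (R2) follows from \eqref{phi} and
\eqref{rank}. By Proposition \ref{abstract}, the set of $t\in\R^D$ with
$V\in\mathcal E\cap\mathcal U_D$ has Lebesgue measure zero. The coefficients
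are independent and have densities, so Fubini's theorem proves the claim.

Fix a potential outside the union of these countably many null sets. Given
$B$, $\lambda$ and $\alpha_0$, the set
\[
\Omega_*=\{(s,y)\in\cJ\times\R:\ -y/\tau(\lambda,\alpha_0,s)\in B\}
\]
has measure $\mu$. Choose $\Omega$ as above, contained in the interior of
$\Omega_*$, with $|\Omega|>\mu-\epsilon$. The same $\Omega$ serves for nearby
$(\lambda,\alpha_0)$. By compactness, finitely many sets $\Omega$ serve for
all $(\lambda,\alpha_0)$, with a uniform distance from the boundary of
$\Omega_*$.

Any $(h,\lambda,\alpha_0)$ is within $\cO(h^4)$ of one of the discrete
parameter values. Passing from one to the other changes each point
$h(l+\frac{n-2}2)$ by $\cO(h^3)$, and the value of $u$ there by $\cO(h^2)$.
Put $\alpha=\alpha_0+h^{3/2}\theta$. A hit for the discrete parameters
therefore gives a point $s\in\Sigma_h$ and an integer $m$ such that
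\[
\Phi(\lambda,\alpha,s;h)=hm+h^2y,
\]
with $(s,y)$ within $\cO(h)$ of $\Omega$. There is then a root at
$\alpha-h^2y/\tau+\cO(h^3)$, and for small $h$ it lies in $\alpha+h^2B$. Thus
$\mathcal N_h(\alpha,B)$ is at least the number of hits, and \eqref{lower}
gives the assertion with $2\epsilon$ in place of $\epsilon$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Fix a potential for which Proposition \ref{random} holds, and fix $n$,
$\lambda>0$ and $J$.

We begin with an observation. Consider a family of sets of $\ell/h+\cO(1)$
points of $\T$, counted with multiplicity, and let $M_h(\theta,B)$ be the
number of points in $\theta+hB$. Suppose that
\begin{equation}\label{dom}
\liminf_{h\to0}\frac{|\{\theta\in\Gamma:\ M_h(\theta,B)\geq j\}|}{|\Gamma|}
\geq\cP_j(\ell|B|)\qquad\text{for all }\Gamma,\ B,\ j.
\end{equation}
Take $B=[0,1]$, replace $\Gamma$ by a slightly smaller arc, and sum over
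$j\geq1$. It follows that every arc $\Gamma$ contains at least
$(\ell|\Gamma|-o(1))/h$ points. The same bound for the complementary arc
shows that \emph{the points are equidistributed}. The average of
$M_h(\cdot,B)$ over $\Gamma$ therefore tends to $\ell|B|$. By Lemma
\ref{poisson}(ii), \emph{the limit in \eqref{dom} exists and equals the right
side}. It thus suffices to prove \eqref{dom} for $N_h$, with $\ell=|J|$.

Take any system with $\lambda\in\Lambda$, and use the function \eqref{typeP}.
A number $\alpha$ is a root belonging to $s$ exactly when
$\alpha/h\equiv\varphi(\lambda,s;h)/h$ modulo $1$. Lift $\Gamma$ to an
interval in $[0,2]$. Up to a remainder of length less than $h^{3/2}$, divide
$h\Gamma$ into intervals of length $h^{3/2}$, and apply Proposition
\ref{random} to each. We find that the points
\begin{equation}\label{model}
h^{-1}\varphi(\lambda,s;h)\in\T,\qquad s\in\Sigma_h,
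\end{equation}
satisfy \eqref{dom} with $\ell=|\cJ|$. In particular they are
equidistributed.

Let $\epsilon>0$. By Sard's theorem there are disjoint compact intervals
$J_1,\dots,J_p$ in the interior of $J$, with rational endpoints and total
length greater than $|J|-\epsilon$, on which $(\lambda,s)$ is regular. They
remain regular for energies in a small rational interval $\Lambda$ about
$\lambda$.

Apply the preceding paragraph first to each of the finitely many branches of
wells over these rectangles. By \eqref{phi}, the numbers $\cA_Z/(\pi h)$ are
equidistributed modulo $1$. Hence there is $\epsilon_1>0$ such that, for
small $h$, at most $\epsilon/h$ of the values of $l$ in question have a well
with $|\cos(\cA_Z/h)|<\epsilon_1$. We call these $l$ resonant.

Next apply it to the system of the unbounded zones, and let $M_h$ count the
points \eqref{model}. If $l$ is not resonant, its point differs from
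$\omega_l$ by $\cO(h^2)$, by Lemma \ref{wkb}(i). Let $B'$ be a compact window
in the interior of $B$. The set of $\theta$ for which $\theta+hB'$ contains
the point of a resonant $l$ has measure at most $\epsilon|B|$. Outside this
set, $N_h(\theta,B)\geq M_h(\theta,B')$ for small $h$. Therefore
\[
\liminf_{h\to0}\frac{|\{\theta\in\Gamma:\ N_h(\theta,B)\geq j\}|}{|\Gamma|}
\geq\cP_j\bigl((|J|-\epsilon)|B'|\bigr)-\frac{\epsilon|B|}{|\Gamma|}.
\]
Letting $\epsilon\to0$ and $|B'|\to|B|$ proves \eqref{dom} for $N_h$.
\end{proof}

\section{Applications}\label{sapp}

\subsection{Gaps between Phase Shifts}

\begin{Co}\label{gaps}
Let $V$ be an admissible random potential. Almost surely, for all $n\geq2$,
$\lambda>0$, $J$ and $\sigma>0$, the following holds. Among the gaps between
consecutive points $\omega_l\in\T$, $hl\in J$, the proportion which exceed
$\sigma h/|J|$ tends to $e^{-\sigma}$ as $h\to0$.
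\end{Co}

\begin{proof}
Let $\gamma_i$ be the lengths of the gaps. For $a>0$,
\[
\sum_i(\gamma_i-ha)_+=|\{\theta\in\T:\ N_h(\theta,[0,a])=0\}|
\longrightarrow e^{-|J|a}.
\]
The left side is convex in $a$ and the limit is differentiable, so the right
derivatives converge. This means that
$h\,\#\{i:\gamma_i>ha\}\to|J|e^{-|J|a}$. Take $a=\sigma/|J|$.
\end{proof}

\subsection{Bound States}

Let $n=2$. Let $E_1\leq E_2\leq\cdots$ be the negative eigenvalues of the
radial parts of $P(h)$ in all degrees $l\geq0$. Thus the two states with
angular momenta $\pm l$ are counted once. Put
\[
\varrho(E)=\frac12\int_{\{r>0:\ V(r)<E\}}r\,dr.
\]

\begin{Th}\label{bound}
Let $V$ be an admissible random potential. Almost surely, for every compact
interval $I\subset(-\infty,0)$, every window $B$, $j\geq0$ and $a>0$,
\begin{align*}
\lim_{h\to0}\bigl|\{E\in I:\ \#\{i:E_i\in E+h^2B\}=j\}\bigr|
&=\int_Ie^{-\varrho(E)|B|}\frac{(\varrho(E)|B|)^j}{j!}\,dE,\\
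\lim_{h\to0}h^2\,\#\{i:\ E_i,E_{i+1}\in I,\ E_{i+1}-E_i>h^2a\}
&=\int_I\varrho(E)e^{-\varrho(E)a}\,dE.
\end{align*}
\end{Th}

\begin{proof}
Write $M_h(E)=\#\{i:E_i\in E+h^2B\}$. For the function \eqref{typeE} and a
well $Z$ we have $\tau=\pi^{-1}\int_Ze^{2x}(g-s^2)^{-1/2}dx$. Hence, at the
energy $E$,
\[
\int_0^\infty\sum_Z\tau\,ds=\frac12\int_{\{g>0\}}e^{2x}dx=\varrho(E).
\]
Fix $E\in I$. By Sard's theorem there is a system, with $E$ in the interior
of $\Lambda$, for which $\int_{\cJ}\tau\,ds$ is as close to $\varrho(E)$ as
we please. By Lemma \ref{wkb}(ii), its roots lie within $\cO(h^3)$ of levels
$E_i$ with distinct indices. Apply Proposition \ref{random} to compact
windows in the interior of $B$. We obtain
\[
\liminf_{h\to0}|\{\theta\in[0,1]:\ M_h(E+h^{3/2}\theta)\geq j\}|
\geq\cP_j(\varrho(E)|B|).
\]
Integration over $E\in I$ and Fatou's lemma give
\[
\liminf_{h\to0}|\{E\in I:\ M_h(E)\geq j\}|\geq\int_I\cP_j(\varrho(E)|B|)\,dE.
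\]

By the Weyl law, $P(h)$ has $h^{-2}(2\int_I\varrho+o(1))$ eigenvalues in $I$.
Those with $l\geq1$ occur in pairs, and $\cO(h^{-1})$ have $l=0$. Hence
$\int_IM_h\,dE\to|B|\int_I\varrho\,dE$, and Lemma \ref{poisson}(ii) proves
the first formula.

For the second, let $\gamma_i$ be the lengths of the intervals into which the
levels divide $I$. The first formula, with $j=0$ and $B=[0,a]$, gives
$\sum_i(\gamma_i-h^2a)_+\to\int_Ie^{-\varrho a}dE$. We differentiate in $a$,
using convexity as in Corollary \ref{gaps}.
\end{proof}

\subsection{Spheres of Revolution}

Let $z\in[-1,1]$ be the height on the round sphere $\mathbb S^2$, and
multiply the round metric by $e^{2U(z)}$. Suppose that
$U=U_0+\sum_it_iW_i$, where the $t_i$ are independent and have densities, the
series converges almost surely in $C^\infty([-1,1])$, and the $W_i$ span a
dense subspace. Let $E_1\leq E_2\leq\cdots$ now be the eigenvalues of the
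positive Laplacian in the angular modes $l\geq0$.

\begin{Th}\label{sphere}
Almost surely, for every $\sigma>0$,
\[
\lim_{M\to\infty}\frac1M\,\#\Bigl\{i\leq M:\
E_{i+1}-E_i>\frac{8\pi\sigma}{\operatorname{Area}}\Bigr\}=e^{-\sigma}.
\]
\end{Th}

\begin{proof}
Put $z=\tanh x$, $\lambda=h^2E$ and $s=hl$. Separation of variables gives the
differential equation in \eqref{ode}, with
\[
g=\lambda\,e^{2U(\tanh x)}\cosh^{-2}x,\qquad\lambda>0.
\]
All the zones are wells, and $\partial_\lambda g>0$. The construction of
$\varphi$ and the proof of Lemma \ref{wkb}(ii) use only neighborhoods of the
wells, and apply without change. In \eqref{variation} the factor
$-e^{2x}W(e^x)$ is replaced by $g(x)W(\tanh x)$, which can again be any test
function. So Lemma \ref{indep} holds. Proposition \ref{random} follows for
the function \eqref{typeE}, now with $\Lambda\subset(0,\infty)$. Finally,
\[
\int_0^\infty\sum_Z\tau\,ds=\frac14\int_\R\partial_\lambda g\,dx
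=\frac{\operatorname{Area}}{8\pi}=:\varrho,
\]
which is half the density in the Weyl law. The proof of Theorem \ref{bound},
applied to the levels $h^2E_i$, now gives
\[
h^2\,\#\{i:\ h^2E_i\in[\epsilon,1],\ E_{i+1}-E_i>a\}
\longrightarrow(1-\epsilon)\varrho e^{-\varrho a}.
\]
Take $a=\sigma/\varrho$, let $\epsilon\to0$, and use the Weyl law once more.
\end{proof}

\appendix
\section{Elements of Semi-Classical Analysis in One Dimension}

We prove Lemma \ref{wkb} by Langer's turning point method, with the error
bounds of Olver \cite[Chapter 11]{O}. Part (ii) is the Bohr--Sommerfeld rule
to second order, for which see also \cite{HR,CdV}. In this appendix
$q=g-s^2$.

\smallskip\noindent
{\it Approximate solutions.}
Let $x_0$ be the left endpoint of a zone. Define $y(x)$ on the zone and
slightly to its left by $yy'^2=q$, $y(x_0)=0$, $y'>0$. Since $q'(x_0)>0$,
this function is smooth in $x$ and in the parameters. Let $\{\zeta,x\}$
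denote the Schwarzian derivative. For any $\zeta$ with $\zeta'>0$, the
functions
\begin{equation}\label{airy}
\zeta'^{-1/2}\operatorname{Ai}(-h^{-2/3}\zeta),\qquad
\zeta'^{-1/2}\operatorname{Bi}(-h^{-2/3}\zeta)
\end{equation}
solve $h^2w''+\tilde qw=0$, where
$\tilde q=\zeta\zeta'^2+\frac12h^2\{\zeta,x\}$. We take
\[
\zeta=y+h^2v(y),\qquad v(y)=\int_0^1F(y\xi^2)\,d\xi,\qquad
F=-\frac{\{y,x\}}{2y'^2},
\]
with $F$ regarded as a function of $y$. Then $v+2y\partial_yv=F$, so that
$\tilde q=q+\cO(h^4)$ locally uniformly.

\smallskip\noindent
{\it The unbounded zone.}
As $x\to\infty$ we have $q=e^{2x}(2\lambda+\cO(e^{-x}))$ and
$y=e^{2x/3}(c+\cO(e^{-x}))$, and these expansions may be differentiated in
$x$ and in the parameters. Hence $F$ and $v$ are symbols in $y$ of orders
$-2$ and $-\frac12$. It follows that $\tilde q-q=\cO(h^4)$ uniformly on
$[x_1,\infty)$, where $x_1$ lies a small fixed distance to the left of $x_0$.
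Set
\[
\cA_2=\frac1\pi\lim_{y\to\infty}\sqrt y\,v(y)
=\frac1{2\pi}\int_0^\infty F(y)y^{-1/2}dy.
\]
The integrals defining $\cA$ and $\cA_2$ converge at infinity together with
their derivatives in the parameters, locally uniformly in $V\in\cV$. This
gives the regularity asserted in the lemma. Moreover,
\begin{equation}\label{zetainf}
\tfrac23\zeta^{3/2}=\sqrt{2\lambda}\,r-\tfrac12\pi s+\pi\varphi+o(1),
\qquad r\to\infty.
\end{equation}

By Olver's bounds, \eqref{ode} has solutions $w_A,w_B$ on $[x_1,\infty)$
which agree with the functions \eqref{airy}, together with their first
derivatives, up to an error
\[
\cO\Bigl(h^{-1}\int_{x_1}^\infty|\tilde q-q|\,|\zeta|^{-1/2}\zeta'^{-1}dx
\Bigr)=\cO(h^3)
\]
relative to the usual envelopes of the Airy functions. Recall that
\[
\operatorname{Ai}(-\xi)=\pi^{-1/2}\xi^{-1/4}
\bigl(\sin(\tfrac23\xi^{3/2}+\tfrac\pi4)+o(1)\bigr),\qquad\xi\to\infty.
\]
By \eqref{zetainf}, $w_A$ has the form \eqref{defphase}, with
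$\varphi/h+\cO(h^3)$ in place of $\omega_l$.

Let $w$ be the real regular solution. We claim that $ww'>0$ at $x_1$. This
inequality holds near $x=-\infty$, and it persists as long as $q<0$. Suppose
that it holds at a fixed point of the barrier to the left of a well $Z$. By
the leading order connection formulas, in the barrier to the right of $Z$ the
solution is a non-zero multiple of
\[
\bigl(2\cos(\cA_Z/h)+\cO(h)\bigr)w_++\cO(1)w_-.
\]
Here $w_\pm$ are the exponentially increasing and decreasing WKB solutions,
normalized at the right endpoint of $Z$. If $|\cos(\cA_Z/h)|\geq\epsilon$,
the first term dominates at any fixed distance from that endpoint, and
$ww'>0$ there. Induction over the wells proves the claim.

Write $w=c_Aw_A+c_Bw_B$. At $x_1$, the quotients $hw_A'/w_A$ and $hw_B'/w_B$
tend to $\sqrt{|q|}$ and $-\sqrt{|q|}$ respectively, and $w_A/w_B$ is
exponentially small. The claim forces $|c_Bw_B|\leq2|c_Aw_A|$ at $x_1$. Thus
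$c_B/c_A$ is exponentially small, which proves (i).

\smallskip\noindent
{\it Wells.}
Construct the first function in \eqref{airy} at the left endpoint of the well
and, after reflecting $x$, at the right endpoint. Near the midpoint of the
well, the asymptotic series of $\operatorname{Ai}$ shows that the two
functions are constant multiples of
\[
q^{-1/4}\bigl(\sin(\Theta_\pm/h+\pi/4)+\cO(h^2)\bigr),
\]
and $h\partial_x$ may be applied to these expansions. Here $\Theta_\pm$ is
the integral of $\sqrt q$ between $x$ and the respective endpoint, plus $h^2$
times a smooth function of $x$ and the parameters. We define $\cA_2$ by
requiring that $\Theta_++\Theta_-=\cA+\pi h^2\cA_2$ at the midpoint. It has
the asserted regularity.

If $\varphi\in h\Z$, then $(\Theta_++\Theta_-)/h\in\pi(\Z+\frac12)$ at the
midpoint. Up to a sign, the two normalized functions then have the same
semi-classical Cauchy data there modulo $\cO(h^2)$. They therefore agree to
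this order on a neighborhood. Glue them with a partition of unity, and cut
off in the adjacent barriers. This gives a normalized quasimode of the radial
operator, with energy $\lambda$ and error $\cO(h^3)$.

Quasimodes from the same well have energies at least $ch$ apart. Quasimodes
with nearby energies from different wells have disjoint supports. The
spectral theorem, applied to each of the resulting clusters of boundedly many
orthogonal quasimodes, gives (ii).\qed

\begin{thebibliography}{99}

\bibitem{A} I. Alexandrova, Structure of the short range amplitude for
general scattering relations, \emph{Asymptot. Anal.} 50 (2006), 13--30.

\bibitem{BT} M. V. Berry and M. Tabor, Level clustering in the regular
spectrum, \emph{Proc. Roy. Soc. London A} 356 (1977), 375--394.

\bibitem{BS} R. Bl\"umel and U. Smilansky, Random-matrix description of
chaotic scattering: semiclassical approach, \emph{Phys. Rev. Lett.} 64
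(1990), 241--244.

\bibitem{CdV} Y. Colin de Verdi\`ere, Bohr--Sommerfeld rules to all orders,
\emph{Ann. Henri Poincar\'e} 6 (2005), 925--936.

\bibitem{DGHH} K. Datchev, J. Gell-Redman, A. Hassell and P. Humphries,
Approximation and equidistribution of phase shifts: spherical symmetry,
\emph{Comm. Math. Phys.} 326 (2014), 209--236.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Quadratic forms of
signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori,
\emph{Ann. of Math.} 161 (2005), 679--725.

\bibitem{GHZ} J. Gell-Redman, A. Hassell and S. Zelditch, Equidistribution of
phase shifts in semiclassical potential scattering,
\emph{J. London Math. Soc.} 91 (2015), 159--179.

\bibitem{HR} B. Helffer and D. Robert, Puits de potentiel g\'en\'eralis\'es
et asymptotique semi-classique,
\emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 41 (1984), 291--331.

\bibitem{I} M. Ingremeau, Equidistribution of phase shifts in trapped
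scattering, arXiv:1602.00141.

\bibitem{Maj} P. Major, Poisson law for the number of lattice points in a
random strip with finite area, \emph{Probab. Theory Related Fields} 92
(1992), 423--464.

\bibitem{Mar1} J. Marklof, The Berry--Tabor conjecture, in \emph{European
Congress of Mathematics (Barcelona, 2000)}, Vol. II, Birkh\"auser, 2001.

\bibitem{Mar2} J. Marklof, Pair correlation densities of inhomogeneous
quadratic forms, \emph{Ann. of Math.} 158 (2003), 419--471.

\bibitem{O} F. W. J. Olver, \emph{Asymptotics and Special Functions},
Academic Press, 1974.

\bibitem{RT} D. Robert and H. Tamura, Asymptotic behavior of scattering
amplitudes in semi-classical and low energy limits,
\emph{Ann. Inst. Fourier} 39 (1989), 155--192.

\bibitem{Sa} P. Sarnak, Values at integers of binary quadratic forms, in
\emph{Harmonic Analysis and Number Theory}, CMS Conf. Proc. 21, 1997.

\bibitem{Si} Ya. G. Sinai, Poisson distribution in a geometric problem,
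\emph{Adv. Soviet Math.} 3 (1991), 199--214.

\bibitem{Va} J. M. VanderKam, Correlations of eigenvalues on
multi-dimensional flat tori, \emph{Comm. Math. Phys.} 210 (2000), 203--223.

\bibitem{ZZ} S. Zelditch and M. Zworski, Spacing between phase shifts in a
simple scattering problem, \emph{Comm. Math. Phys.} 204 (1999), 709--729.

\end{thebibliography}

\end{document}
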